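\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\vol}{vol}

\title{Eliminating incompressible surfaces from surface bundles and Heegaard splittings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a closed orientable surface of genus at least two. We show that infinitely many hyperbolic $F$-bundles over the circle contain no closed incompressible surface other than the fiber. This answers a question of Agol. The same construction gives non-Haken hyperbolic 3-manifolds that converge to $\mathbb H^3$ in the sense of Benjamini and Schramm.
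\end{abstract}

\maketitle

\section{Overview}

Let $F$ be a closed orientable surface of genus $g\ge 2$. We construct closed hyperbolic 3-manifolds containing $F$ in which no incompressible surface, whatever its genus, crosses $F$ in an essential way. When $F$ is a fiber, we obtain for every $g$ infinitely many bundles in which the fiber is the only closed incompressible surface (Corollary~\ref{bundles}). The existence of such bundles with fibers of arbitrarily high genus was left open by Agol in 2002 \cite[Section 4]{Agol}. When $F$ is a Heegaard surface, we obtain non-Haken manifolds. These can be chosen so that, for any $R$ and $\delta>0$, the points of injectivity radius less than $R$ make up less than a fraction $\delta$ of the volume (Theorem~\ref{thick}).

The second result bears on the problem, going back to Cooper, of whether a large injectivity radius forces a closed hyperbolic 3-manifold to be Haken; see \cite[Problem 3.58]{Kirby} and \cite{CD}. Calegari and Dunfield, with a later contribution of Boston and Ellenberg, found rational homology spheres of arbitrarily large injectivity radius, but these are Haken \cite{CD,BE}. Brock and Dunfield found integer homology spheres that have large injectivity radius on most of their volume \cite{BD}. Theorem~\ref{thick} shows that this last property does not force an incompressible surface. Our manifolds do contain short geodesics, so the problem in its original form is not settled here.

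Surfaces of bounded genus are much easier to exclude. A gluing map with large distance in the curve complex rules them out, by work of Hartshorn for Heegaard splittings \cite{Hartshorn} and of Bachman and Schleimer for bundles \cite{BS}. For a recent application see \cite{BDe}. There are also general upper bounds. The number of surfaces of fixed Euler characteristic is at most polynomial in the volume \cite{LT}, and in a fixed manifold it is, under mild hypotheses, a quasi-polynomial function of the Euler characteristic \cite{DGR}. None of these results excludes all genera at once.

That was first done for bundles with fiber a punctured torus \cite{FH,CJR}. The closest earlier work is that of Agol, who did it for certain bundles with fiber a sphere with any number of punctures, and deduced that non-Haken manifolds can have large Heegaard genus \cite{Agol}. Worden later found small knots of large Heegaard genus \cite{Worden}. We take from Agol the idea of drilling out the curves of a path of pants decompositions and then twisting along them, using a theorem of Hatcher \cite{Hatcher}. His analysis of the remaining surfaces relies on each pair of pants being a punctured disk or annulus, and this has no counterpart on a closed surface.

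One step of our argument parallels the way that Hass, Thompson and Tsvietkova, following Menasco, study alternating links \cite{HTT,Menasco}. There the link lies close to a projection sphere. A closed surface is compressed along annuli running to the link, and what is left is examined one piece at a time. The pieces are restricted enough that the surfaces of a given genus can be counted. Here the link lies close to $F$, and the same compressions free each pair of pants from the surface. We choose the link so that this conclusion spreads, by induction on Euler characteristic, from pairs of pants to the whole of $F$. The new ingredients are the inductive step, which uses Helly's theorem for trees in the manner of Serre \cite{Serre}, and the recursive choice of the link.

\section{Standard position near a level link}\label{standard}

All 3-manifolds are orientable. An incompressible surface is closed, connected, orientable and of positive genus, unless we say that it has boundary. A closed irreducible manifold is {\em non-Haken} if it contains no such surface.

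Let $\cP$ be a pants decomposition of $F$. A {\em piece} of $\cP$ is a component of the surface obtained by cutting $F$ along some subset of $\cP$. The pairs of pants are pieces, and so is $F$. Two boundary circles of a piece may come from the same curve.

A {\em move} replaces one curve of $\cP$ by another. In a {\em torus move} the two curves meet once and lie in a one-holed torus $\Sigma$ that is a piece of $\cP$. In a {\em sphere move} they meet twice and lie in a four-holed sphere $\Sigma$ that is a piece of $\cP$. We call $\Sigma$ the {\em support} of the move. Any two pants decompositions of a compact connected orientable surface are joined by moves \cite{HLS}. A {\em jump} replaces $\cP$ by a decomposition that has no curve in common with it. A {\em path} is a sequence $\cP_0,\dots,\cP_m$ in which each step is a move or a jump.

A {\em cap} is a compact 3-manifold $N$ with a pants decomposition $\cQ$ of $\partial N$, such that $N-\cQ$ has a finite volume hyperbolic metric with totally geodesic boundary. We use three kinds.
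\begin{enumerate}
\item[(a)] A handlebody of genus at least two, with a suitable $\cQ$.
\item[(b)] $F\times I$, with decompositions of the two ends that have no curve in common.
\item[(c)] A compact hyperbolic manifold with totally geodesic boundary, with any $\cQ$.
\end{enumerate}
Caps of type (a) are the convex cores of maximal cusps on the boundary of Schottky space \cite{CCHS}. Types (b) and (c) come from Thurston's uniformization of pared manifolds \cite{Morgan}, since a thrice-punctured sphere in the boundary of a convex core is totally geodesic.

Fix a path $\cP_0,\dots,\cP_m$. Form a closed manifold $M_0$ from $F\times[0,m+1]$ by attaching one cap to each end, or a single cap to both ends. We require the curves of the caps to be glued to $\cP_0\times\{0\}$ and $\cP_m\times\{m+1\}$. Put $\cP_{m+1}=\emptyset$. The {\em level link} $L\subset M_0$ consists of the curves
\[
c\times\{i+\tfrac12\},\qquad 0\le i\le m,\quad c\in\cP_i-\cP_{i+1}.
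\]
Let $X$ be the exterior of $L$, with boundary tori $T_1,\dots,T_r$. On $T_j$ let $\mu_j$ be the meridian and $\lambda_j$ the slope of the level surface. For $k\in\mathbb Z^r$, let $M(k)$ be the result of filling $X$ along the slopes $\mu_j+k_j\lambda_j$.

Such a filling amounts to cutting along a level surface and regluing by a power of a Dehn twist. Hence $F\times[0,m+1]$ is still a product after the filling, and passing from $M_0$ to $M(k)$ only changes the map by which a cap is attached.

Let $S$ be an incompressible surface in $M(k)$. The group $\pi_1M(k)$ acts without inversions on the tree dual to the lifts of $S$ to the universal cover. We call a connected subsurface of a level $F\times\{i\}$ {\em clear} if the image of its fundamental group fixes a point of this tree. This depends only on the conjugacy class of the image, and it holds whenever the subsurface is disjoint from $S$.

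\begin{lemma}\label{properties}
The manifolds $X$ and $M(k)$ have the following properties.
\begin{enumerate}
\item\label{Hyp} The interior of $X$ has a complete hyperbolic metric of finite volume. For each jump in the path, the interior of the corresponding cap of type {\rm(b)} embeds isometrically in it.
\item\label{Twist} For any positive integers $q$ and $k_0$, there is a vector $k$ whose entries are multiples of $q$ larger than $k_0$, such that $M(k)$ is hyperbolic and every incompressible surface in $M(k)$ can be isotoped into $X$.
\item\label{Persist} If $Y$ is a piece of $\cP_i$, then $Y\times\{i\}$ and $Y\times\{i+1\}$ carry conjugate subgroups of $\pi_1M(k)$.
\item\label{Pants} If an incompressible surface $S\subset M(k)$ lies in $X$, then $P\times\{i\}$ is clear for every pair of pants $P$ of $\cP_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be a pair of pants of $\cP_i$. Each of its boundary curves stays in the path up to some index $j\ge i$, and is then a component of $L$ at height $j+\frac12$. The vertical annulus running up to that component misses the rest of $L$. Adding three such annuli to $P\times\{i\}$ gives a properly embedded pair of pants $\hat P\subset X$.

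Property (\ref{Hyp}) is proved as in \cite[Lemma 2.3]{Agol}. Take one copy of $\hat P$ for each maximal run of indices during which $P$ is present. These can be made disjoint. They cut $X$ into the attached caps, a cap of type (b) for each jump, and a region $\Sigma\times I$ for each move. Agol shows that a region of the last kind is built from one or two regular ideal octahedra, with the pairs of pants as totally geodesic boundary. Any homeomorphism between hyperbolic thrice-punctured spheres is isotopic to an isometry, so the metrics fit together.

For (\ref{Twist}) we fill the tori one at a time. Write $X_j$ for the result of filling $T_1,\dots,T_j$, with $X_0=X$. By Thurston's Dehn filling theorem \cite{Notes}, all the $X_j$ are hyperbolic once the entries of $k$ are large enough.

Hatcher's theorem \cite{Hatcher} states that in a compact irreducible 3-manifold bounded by one torus, only finitely many slopes bound incompressible, $\partial$-incompressible surfaces. The same then holds for those surfaces in $X_{j-1}$ whose boundary lies entirely on $T_j$. To see this, glue nontrivial knot exteriors to the other tori. These tori remain incompressible, so the surfaces remain incompressible and $\partial$-incompressible. Having chosen $k_1,\dots,k_{j-1}$, we choose $k_j$ so that its slope avoids this finite set.

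Now isotope an incompressible surface $S\subset X_j$ to meet the last filling solid torus in as few meridian disks as possible. Suppose this number is positive. Then $S\cap X_{j-1}$ is connected and incompressible. It is not a boundary parallel annulus, since $S$ is not a sphere, and so it is $\partial$-incompressible. This contradicts the choice of $k_j$. Thus $S$ lies in $X_{j-1}$, where it is again incompressible. Descending from $j=r$ to $j=1$ proves (\ref{Twist}).

For (\ref{Persist}), shrink $Y$ slightly away from its boundary. The components of $L$ in $Y\times[i,i+1]$ are then level curves in its interior, so this region is still a product after filling.

For (\ref{Pants}), note that $X$ is irreducible and $S$ is incompressible in $X$. So we can isotope $S$ until every curve of $S\cap\hat P$ is essential in $\hat P$. Each such curve is parallel to $\partial\hat P$, and so is joined to $L$ by an annulus. These are the analogs of the meridianal compressions in \cite{Menasco,HTT}. Removing the annuli from $\hat P$ leaves a smaller copy of $\hat P$ that is disjoint from $S$.
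\end{proof}

\section{Clearing one-holed tori and four-holed spheres}

In this section and the next, $\pi_1F$ acts on a tree, and a piece is clear if its fundamental group has a fixed point. We use three standard facts \cite[Section I.6]{Serre}. A nonempty fixed set is a subtree. If an element $b$ has a fixed point, then for every point $p$ it fixes the midpoint of the segment from $p$ to $bp$. Finally, three subtrees that meet in pairs have a common point, which is Helly's theorem for trees.

We first treat the pieces of Euler characteristic $-1$ or $-2$ that support a move.

\begin{lemma}\label{small}
Suppose $\cP$ and $\cP'$ differ by a move with support $\Sigma$, and that all their pairs of pants are clear. Then $\Sigma$ is clear.
\end{lemma}

\begin{proof}
There are two cases.

1) $\Sigma$ is a one-holed torus. Its fundamental group has a basis $a,b$ representing the old and the new curve. The pair of pants of $\cP$ in $\Sigma$ carries the subgroup $\langle a,bab^{-1}\rangle$, which fixes some point $p$. So $a$ fixes $p$ and $b^{-1}p$, and hence the segment between them. The element $b$ has a fixed point, since it is carried by a pair of pants of $\cP'$. It therefore fixes the midpoint of this segment, and so does $\pi_1\Sigma$.

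2) $\Sigma$ is a four-holed sphere. Write
\[
\pi_1\Sigma=\langle x,y,z,w\mid xyzw=1\rangle ,
\]
where the generators represent the boundary circles, the old curve is $xy$, and the new curve is $yz$. The four pairs of pants carry the subgroups $\langle x,y\rangle$, $\langle z,w\rangle$, $\langle y,z\rangle$ and $\langle w,x\rangle$. Thus each of $\Fix(y)$ and $\Fix(w)$ meets both $\Fix(x)$ and $\Fix(z)$.

Suppose $\Fix(x)$ and $\Fix(z)$ are disjoint. Then the shortest segment joining them lies in $\Fix(y)$ and in $\Fix(w)$. Its endpoint in $\Fix(x)$ is fixed by $x$, $y$ and $w$, and so by $z$. This is a contradiction. Hence $\Fix(x)$, $\Fix(y)$ and $\Fix(z)$ meet in pairs, and they have a common point. These three elements generate $\pi_1\Sigma$.
\end{proof}

\section{Dividing a piece into smaller pieces}\label{dividing}

Two overlapping clear pieces need not have a clear union. We show that they do when their boundaries differ by a single move of a suitable kind.

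Let $\cP\to\cP'$ be a move whose support $\Sigma$ lies in a piece $Y$ of both decompositions, with the old and new curves in the interior of $Y$. We say that the move {\em divides} $Y$ in the following two cases. In each we define a piece $Y^-$ of $\cP$ and a piece $Y^+$ of $\cP'$.
\begin{enumerate}
\item[(i)] The move is a torus move. Then $Y^-$ is $Y$ cut along the old curve, and $Y^+$ is $Y$ cut along the new curve.
\item[(ii)] The move is a sphere move, and three of the boundary circles of $\Sigma$ are boundary circles of $Y$. Call the fourth circle $y$, choosing it arbitrarily if $Y=\Sigma$. Each of the two curves separates $Y$. Then $Y^-$ is the side of the old curve that contains $y$, and $Y^+$ is the side of the new curve that contains $y$.
\end{enumerate}
In case (i) the genus drops by one and $\chi$ is unchanged. In case (ii) the genus is unchanged and $|\chi|$ drops by one. So in both cases $Y^-$ and $Y^+$ are simpler than $Y$, as measured by $|\chi|$ plus the genus.

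\begin{lemma}\label{step}
Suppose a move $\cP\to\cP'$ divides $Y$. If $Y^-$, $Y^+$ and all the pairs of pants of $\cP$ and $\cP'$ are clear, then $Y$ is clear.
\end{lemma}

\begin{proof}
In case (i), let $y$ denote $\partial\Sigma$. In both cases $Y$ is the union of $\Sigma$ and a connected set $C$ that meets $\Sigma$ exactly in $y$. If $Y=\Sigma$, then $C$ is the circle $y$. Take the base point on $y$, and choose generators of $\pi_1\Sigma$ as in Lemma~\ref{small}. Put
\[
(u^-,u^+)=(a,b)\ \text{ in case (i)},\qquad (u^-,u^+)=(x,z)\ \text{ in case (ii)}.
\]
The generators can be chosen so that the loop $u^-$ misses the old curve and the loop $u^+$ misses the new curve. Then $\pi_1Y^-$ contains $\pi_1C$ and $u^-$, and $\pi_1Y^+$ contains $\pi_1C$ and $u^+$. Moreover $\pi_1Y$ is generated by $\pi_1C$, $u^-$ and $u^+$.

Since $Y^-$ and $Y^+$ are clear, $\Fix(\pi_1C)$ meets both $\Fix(u^-)$ and $\Fix(u^+)$. The last two sets meet because $\Sigma$ is clear, by Lemma~\ref{small}. The three subtrees have a common point, which is fixed by $\pi_1Y$.
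\end{proof}

We now describe the paths along which Lemma~\ref{step} can be applied repeatedly. The definition is by induction on the complexity of $Y$. A path {\em sweeps} $Y$ if $Y$ is a piece of each of its decompositions and one of the following holds:
\begin{itemize}
\item $Y$ is a pair of pants;
\item some step $\cP_i\to\cP_{i+1}$ is a move that divides $Y$, some subpath $\cP_h,\dots,\cP_i$ sweeps $Y^-$, and some subpath $\cP_{i+1},\dots,\cP_j$ sweeps $Y^+$.
\end{itemize}
A path that sweeps $F$ still does so after it is extended in any way at either end.

\begin{lemma}\label{exists}
Let $Y$ be a piece of $\cP$. There is a path of moves from $\cP$ to itself that changes only curves in the interior of $Y$ and sweeps $Y$.
\end{lemma}

\begin{proof}
We use induction on $|\chi|$ plus the genus. For a pair of pants, take the path with no steps.

Otherwise $Y$ either contains a one-holed torus, or is planar with at least four boundary circles. In the second case it contains a four-holed sphere with three of its boundary circles on $\partial Y$. So there is a move $\cP'\to\cP''$ that divides $Y$, where $\cP'$ and $\cP''$ agree with $\cP$ outside the interior of $Y$.

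Go from $\cP$ to $\cP'$ by moves inside $Y$. Follow a path from $\cP'$ to itself that sweeps $Y^-$, make the move to $\cP''$, and follow a path from $\cP''$ to itself that sweeps $Y^+$. These two paths exist by induction. Then return to $\cP$ by moves inside $Y$.
\end{proof}

\section{Eliminating the surfaces}\label{eliminating}

We return to the manifolds $M(k)$ of Section~\ref{standard}. The point of the next theorem is that one path works for all caps, and for surfaces of every genus.

\begin{theorem}\label{main}
Suppose the path $\cP_0,\dots,\cP_m$ sweeps $F$, and let $q$ and $k_0$ be positive integers. There is a vector $k$, with entries multiples of $q$ larger than $k_0$, such that $M(k)$ is hyperbolic and $F$ is clear for every incompressible surface $S\subset M(k)$. That is, the image of $\pi_1F$ is conjugate into the fundamental group of a component of $M(k)-S$.
\end{theorem}

\begin{proof}
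Choose $k$ by Lemma~\ref{properties} (\ref{Twist}), and isotope $S$ into $X$. We claim that if a subpath $\cP_h,\dots,\cP_j$ sweeps a piece $Y$, then $Y\times\{t\}$ is clear for each integer $t$ with $h\le t\le j+1$. By Lemma~\ref{properties} (\ref{Persist}), it is enough to check one such $t$.

For a pair of pants the claim is Lemma~\ref{properties} (\ref{Pants}). Otherwise let $\cP_i\to\cP_{i+1}$ be the move that divides $Y$ in the definition of sweeping. We work on the level $F\times\{i+1\}$. By induction, both $Y^-$ and $Y^+$ are clear on this level. So are the pairs of pants of $\cP_i$ and $\cP_{i+1}$, by Lemma~\ref{properties} (\ref{Persist}) and (\ref{Pants}). Lemma~\ref{step} shows that $Y\times\{i+1\}$ is clear. This proves the claim, and the theorem is the case $Y=F$.
\end{proof}

In the corollaries we use the fact that $\pi_1M(k)$ itself fixes no point of the tree dual to $S$. If it did, then $S$ would separate and $\pi_1S$ would map isomorphically onto the fundamental group of one side. That side would be $S\times I$ \cite[Theorem 10.2]{Hempel}, which is impossible in a closed manifold.

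\begin{corollary}\label{bundles}
For every $g\ge2$ there are infinitely many closed hyperbolic 3-manifolds that fiber over the circle with fiber of genus $g$, and in which every incompressible surface is isotopic to the fiber.
\end{corollary}

\begin{proof}
Take a path that sweeps $F$, and close up $F\times[0,m+1]$ with a single cap of type (b). Then every $M(k)$ is an $F$-bundle. Choose $k$ by Theorem~\ref{main}, and let $S\subset M(k)$ be incompressible.

The subgroup $\pi_1F$ is normal, so its fixed set is a nonempty invariant subtree. This subtree is not a point, so it contains an edge. There is only one orbit of edges, and hence $\pi_1F\subset\pi_1S$. Both are closed surface groups, so the index is finite. As $\pi_1M(k)/\pi_1F\cong\mathbb Z$ has no torsion, the two groups are equal. So $S$ is homotopic to the fiber, and is isotopic to it by \cite[Corollary 5.5]{Waldhausen}.

As $k_0\to\infty$, the cores of the filling solid tori become arbitrarily short geodesics. Thus infinitely many manifolds occur.
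\end{proof}

\begin{corollary}\label{nonhaken}
If both caps are handlebodies, then the manifold $M(k)$ of Theorem~\ref{main} is non-Haken.
\end{corollary}

\begin{proof}
Now $F$ is a Heegaard surface, so $\pi_1F$ maps onto $\pi_1M(k)$. An incompressible surface would give a tree on which $\pi_1M(k)$ has a fixed point.
\end{proof}

Every closed 3-manifold can be taken as $M_0$ in Corollary~\ref{nonhaken}. It is natural to ask how far finite quotients detect incompressible surfaces \cite{CL}, and the next result shows that quotients of bounded order do not.

\begin{corollary}\label{quotients}
Let $M_0$ be any closed 3-manifold and let $q\ge1$. There is a non-Haken hyperbolic manifold $M$ such that $\pi_1M$ and $\pi_1M_0$ have the same quotients of exponent dividing $q$. Also, for every $g\ge2$ there is a non-Haken hyperbolic manifold whose rank and Heegaard genus both equal $g$.
\end{corollary}

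\begin{proof}
Take a Heegaard splitting of $M_0$ of genus at least two, and make each handlebody a cap. Join the two pants decompositions by a path that sweeps $F$. Let $M=M(k)$ be given by Theorem~\ref{main}. Since $q$ divides $k_j$, the relations $\mu_j=1$ and $\mu_j\lambda_j^{k_j}=1$ are equivalent in a group of exponent dividing $q$. This proves the first statement.

For the second, take $q=2$ and let $M_0$ be the connected sum of $g$ copies of $S^1\times S^2$, with its splitting of genus $g$. Then $M$ has a splitting of genus $g$, and $H_1(M;\mathbb Z/2)$ has dimension $g$.
\end{proof}

Theorem~\ref{main} also gives a version, for boundary of higher genus, of the fact that most Dehn fillings create no new closed incompressible surface.

\begin{corollary}\label{gluing}
Let $N$ and $N'$ be compact hyperbolic 3-manifolds whose boundaries are totally geodesic, connected and of the same genus. They can be glued so that every incompressible surface in the result is isotopic into $N$ or $N'$. If every incompressible surface in $N$ is boundary parallel, then a handlebody can be attached to $N$ to give a non-Haken hyperbolic manifold.
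\end{corollary}

\begin{proof}
Apply Theorem~\ref{main} with caps $N$ and $N'$. Then $F$ is incompressible and can be homotoped off any incompressible surface $S$. It follows from \cite{FHS} that $S$ can be isotoped off $F$.

For the second statement, use $N$ and a handlebody as the caps, and suppose $M(k)$ contains an incompressible surface. Since $\pi_1N$ maps onto $\pi_1M(k)$, it acts on the dual tree with no fixed point, while $\pi_1\partial N$ has a fixed point. By \cite[Proposition 2.3.1]{CS}, such an action gives an incompressible surface in $N$ that misses $\partial N$ and is not boundary parallel. This contradicts the hypothesis.
\end{proof}

\section{Bounding the thin part}\label{thin}

The path in Theorem~\ref{main} can be followed by any jump. We use this to insert a long product region of large injectivity radius. The geometric plan is that of Brock and Dunfield \cite{BD}.

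Let $W$ be a closed hyperbolic bundle with fiber $F$, monodromy $\varphi$ and volume $v$. Write its infinite cyclic cover as $\widetilde W=F\times\mathbb R$, with deck transformation $t(x,s)=(\varphi(x),s+1)$. Let $\pi\colon\widetilde W\to F$ be the projection, so that $\pi t=\varphi\pi$.

Fix a handlebody cap $(H,\cQ)$ with $\partial H=F$, and a path of moves from $\cQ$ to itself that sweeps $F$. For large $n$, the decompositions $\cQ$ and $\varphi^n(\cQ)$ have no curve in common. Add the jump from $\cQ$ to $\varphi^n(\cQ)$ at the end of the path. Attach one copy of $H$ to the bottom of the product by the identity, and one to the top by $\varphi^n$. Let $X_n$ be the exterior of the level link, and let $Q_n\subset X_n$ be the cap of type (b) belonging to the jump.

\begin{lemma}\label{volume}
$\vol(X_n)\le nv+o(n)$.
\end{lemma}

\begin{proof}
By the theorem of Gromov and Thurston \cite[Chapter 6]{Notes}, the volume of a finite volume hyperbolic 3-manifold is a universal constant times its simplicial volume, taken relative to the boundary tori. Fix $\epsilon>0$, and choose a real fundamental cycle of $W$ with norm at most $\|W\|+\epsilon$. Lift each of its simplices to $\widetilde W$, obtaining a chain $c$. Then $\partial c=tb-b$, where $b$ is a cycle representing the class of the fiber. Put $b_0=\pi_*b$. The chain
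\[
c_n=\pi_*\bigl(c+tc+\dots+t^{n-1}c\bigr)
\]
lies in $F$, has boundary $\varphi^n_*b_0-b_0$, and has norm at most $n(\|W\|+\epsilon)$.

The level surface in the middle of the jump cuts $X_n$ into two manifolds that do not depend on $n$, and these are glued by $\varphi^n$. In each of them fix a relative fundamental cycle whose boundary on $F$ is $\pm b_0$. Adding $\pm c_n$ gives a relative fundamental cycle of $X_n$. So the simplicial volume of $X_n$ is at most $n(\|W\|+\epsilon)$ plus a constant depending on $\epsilon$.
\end{proof}

We say that an embedding has {\em distortion} at most $1+\eta$ if it changes the length of each path by at most this factor, up or down.

\begin{lemma}\label{charts}
Let $B=F\times[-s,s]\subset\widetilde W$ and let $\eta>0$. There is an integer $j_0$ such that, whenever $j_0\le j\le n-j_0$, there is an embedding $e_j$ of $B$ in the interior of $Q_n$ with distortion at most $1+\eta$. As a map to $Q_n\simeq F$, it is homotopic to $\varphi^j\pi$.
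\end{lemma}

\begin{proof}
If not, the conclusion fails for a sequence of pairs $(n,j)$ with $j\to\infty$ and $n-j\to\infty$. The manifold $Q_n$ is the convex core of a discrete faithful representation of $\pi_1F$. Let $\rho_{n,j}$ be this representation precomposed with $\varphi^j_*$. For $\alpha\in\cQ$, the curves $\varphi^{-j}(\alpha)$ and $\varphi^{n-j}(\alpha)$ are parabolic under $\rho_{n,j}$. After rescaling, they converge to the two invariant measured laminations $\nu^-$ and $\nu^+$ of $\varphi$, which together bind $F$.

Thurston's double limit theorem \cite[Theorem 6.3]{Thurston} states that if two sequences of measured laminations converge to a binding pair and have bounded length in a sequence of such representations, then a subsequence of the representations converges up to conjugacy. Let $\rho$ be the limit. The length of a measured lamination is jointly continuous in the lamination and the representation \cite{Brock}, so $\nu^\pm$ have length zero in $\rho$. They are therefore not realized. Being minimal and filling, they are the ending laminations of $\rho$. By the ending lamination theorem \cite{BCM}, the manifold of $\rho$ is isometric to $\widetilde W$, respecting the markings.

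Thus $\rho$ is tame and its limit set is the whole sphere. In this situation algebraic convergence implies geometric convergence \cite[Section 9]{Canary}. This gives embeddings of $B$, in the required homotopy class, with distortion tending to $1$. Fixed points of loxodromic elements of $\rho$ are dense in the sphere, and they are limits of fixed points for $\rho_{n,j}$. So the convex hulls of the limit sets of $\rho_{n,j}$ eventually contain any given ball in $\mathbb H^3$. Hence the embeddings eventually land in the interior of $Q_n$, a contradiction.
\end{proof}

\begin{theorem}\label{thick}
For every $R>0$ and $\delta>0$ there is a closed non-Haken hyperbolic 3-manifold $M$ with
\[
\vol\{p\in M:\operatorname{inj}_p(M)<R\}<\delta\,\vol(M).
\]
Equivalently, some sequence of non-Haken hyperbolic 3-manifolds converges to $\mathbb H^3$ in the sense of Benjamini and Schramm.
\end{theorem}

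\begin{proof}
Fundamental groups of closed hyperbolic bundles are residually finite, and finite covers of bundles are bundles. So we may choose $W$ with injectivity radius greater than $2R$.

Fix an essential curve $\alpha\subset F$. By compactness and the action of $t$, there is a constant $C$ such that each point of $F\times[i,i+1]\subset\widetilde W$ lies on a loop of length at most $C$ freely homotopic to $\varphi^i(\alpha)$. A loop of bounded length stays within a bounded distance of its geodesic representative. So there is an integer $D$ such that, for all $i$, every loop of length at most $4C$ freely homotopic to $\varphi^i(\alpha)$ lies in $F\times[i-D,i+D]$.

Choose an integer $\ell$ and a number $0<\eta\le 1/3$ with
\begin{equation}\label{choice}
\frac{1}{(1+\eta)^6}\cdot\frac{\ell}{\ell+D+1}>1-\delta .
\end{equation}
Let $U=F\times[0,\ell]$, which has volume $\ell v$. Choose $B=F\times[-s,s]$ containing the $(4C+2R)$-neighborhood of $U$, and take the embeddings $e_j$ of Lemma~\ref{charts}.

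We claim that $e_j(U)$ and $e_{j'}(U)$ are disjoint when $|j-j'|>\ell+D$. Suppose $e_j(u)=e_{j'}(u')$. Through $u'$ there is a loop of length at most $C$ in the class $\varphi^i(\alpha)$, where $0\le i\le\ell$. Its image under $e_{j'}$ has length at most $2C$ and passes through $e_j(u)$, so it lies in $e_j(B)$. Pulling back by $e_j$ gives a loop through $u$ of length at most $4C$ in the class $\varphi^{i+j'-j}(\alpha)$. So $i+j'-j$ is within $D$ of the height of $u$, which lies in $[0,\ell]$. This proves the claim.

Thus $X_n$ contains at least $(n-2j_0)/(\ell+D+1)$ disjoint sets $e_j(U)$. Let $M_n$ be a filling of $X_n$ given by Theorem~\ref{main}. It is non-Haken by Corollary~\ref{nonhaken}. By the Dehn filling theorem \cite{Notes}, we can take $k_0$ so large that the union of the sets $e_j(B)$ embeds in $M_n$ with distortion at most $1+\eta$, and also $\vol(M_n)<\vol(X_n)$.

Each of the resulting embeddings $B\to M_n$ has distortion at most $(1+\eta)^2<2$. The ball of radius $2R$ about a point $u\in U$ is embedded in $B$, and its image contains the ball of radius $R$ about the image of $u$. So no essential loop shorter than $2R$ passes through the image of $u$, and the injectivity radius there is at least $R$. The set of points of $M_n$ with injectivity radius at least $R$ therefore has volume at least
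\[
\frac{n-2j_0}{\ell+D+1}\cdot\frac{\ell v}{(1+\eta)^6}.
\]
By Lemma~\ref{volume} and \eqref{choice}, this is greater than $(1-\delta)\vol(M_n)$ when $n$ is large.
\end{proof}

\begin{remark}
Most long paths sweep $F$. Choose moves at random, by picking a curve uniformly and then, for a sphere move, one of the two ways to regroup the four boundary circles. The definition of sweeping refers only to these choices, and there are finitely many pants decompositions up to homeomorphism. By Lemma~\ref{exists}, the probability that the path fails to sweep $F$ decays exponentially in its length. So Theorem~\ref{main} applies to almost every long path. This is a form, for closed surfaces, of the genericity conjectured in \cite[Section 4]{Agol}.
\end{remark}

\begin{remark}
We give no estimate for the twisting numbers $k_j$, each of which must avoid a finite set depending on the caps and on the earlier choices. The cores of the filling solid tori are short geodesics. It is for this reason that Theorem~\ref{thick} controls the injectivity radius on most of the manifold and not on all of it.
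\end{remark}

\end{document}
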